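\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\pt}{\partial}
\newcommand{\sm}{\setminus}
\newcommand{\tO}{\tilde O}

\begin{document}

\title{Deterministic Minimum Cut in $O(\log^2 n)$ Maximum Flows,\\ Without Expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short, self-contained proof of the theorem of Li and Panigrahi that a minimum Steiner cut of a weighted undirected graph, and in particular a global minimum cut, can be found deterministically with poly-logarithmically many maximum flows. On a graph with $n$ vertices and $m$ edges, our algorithm makes $O(\log^2 n)$ maximum flow calls and spends $O(m\log^2 n)$ additional time. It needs no graph decomposition, no estimate of the optimum, and no division into balanced and unbalanced cases.

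The algorithm repeats two steps. It finds the lightest cut that isolates one terminal, and it then discards a constant fraction of the terminals without losing any lighter cut. The terminals to discard are read off from a single $s$--$t$ minimum cut, the best of $O(\log n)$ candidates specified in advance by an error-correcting code. A ball-packing argument shows that one of the candidates always works.
\end{abstract}

\section{Introduction}

Let $G=(V,E,w)$ be a weighted undirected graph with $n$ vertices and $m$ edges, and let $T\subseteq V$ be a set of at least two \emph{terminals}. A \emph{Steiner min-cut} is a cut of least weight among those with a terminal on each side. The case $T=V$ is the global min-cut problem, and the case $|T|=2$ is the $s$--$t$ min-cut problem. The classical solution, which goes back to Gomory and Hu~\cite{GH61}, takes $|T|-1$ max-flow computations. For the global problem, Karger~\cite{Kar00} gave a randomized near-linear time algorithm, and Kawarabayashi and Thorup~\cite{KT19} gave a deterministic one for simple graphs.

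Li and Panigrahi~\cite{LP20} showed that poly-logarithmically many max-flows suffice for both problems, even deterministically. For any fixed $\epsilon>0$, their algorithm makes $(\log n)^{O(1/\epsilon^4)}$ calls and uses $O(m^{1+\epsilon})$ further time. Its first ingredient, the isolating cut lemma, is elementary. The difficult part is to shrink the terminal set, for which they use a deterministic, weighted, boundary-linked expander decomposition. Ding and Li~\cite{DL24} later lowered the overhead to $\tO(m)$. They replace the expander decomposition by a terminal-strong decomposition, built from a cut-matching game, trimming, and the clustering algorithm of~\cite{HLRW24}.

We show that no decomposition is needed.

\begin{theorem}\label{thm:main}
A Steiner min-cut of a weighted undirected graph can be found deterministically with $O(\log^2|T|)$ calls to $s$--$t$ max-flow and $O(m\log^2|T|)$ additional time. Each call is on an undirected graph with at most $n+2$ vertices and $4m$ edges. If $G$ is an unweighted (multi)graph, then so is the input to every call.
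\end{theorem}

This contains both deterministic theorems of~\cite{LP20} (Theorems~1.1 and~1.3 there) for every $\epsilon>0$. The number of calls is also smaller than the $O(\log^3 n)$ of the randomized algorithm in that paper. The proof assumes nothing beyond the max-flow min-cut theorem and the submodularity of cuts. Substituting known deterministic max-flow algorithms gives the following bounds.

\begin{corollary}
For polynomially bounded integer weights, a Steiner min-cut, and hence a global min-cut, can be found deterministically in $\tO(m\cdot\min(\sqrt m,n^{2/3}))$ time using~\cite{GR98}, and in $m^{1+o(1)}$ time using~\cite{BCK+23}. For unweighted multigraphs, using~\cite{LS20} gives $m^{4/3+o(1)}$ time.
\end{corollary}

\paragraph{Related Results.}
The closest work is that of Lee~\cite{Lee26} on cut-query \emph{certificates} for the min-cut value $\lambda$. His certificate alternates isolating cuts with a step that discards half of the terminals, each of which simultaneously sends $\lambda/2$ units of flow to those retained. Our algorithm has this same outline, and Claim~\ref{clm:hit} below is his observation that such a step is safe. Lee shows that the discarded set exists by splitting off the non-terminals and taking a \emph{maximum} cut of the resulting graph. This suffices for a certificate, but it is not a fast algorithm. Our contribution is to find a suitable set with $O(\log n)$ max-flows, without knowing $\lambda$, and to prove directly that it is large.

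The other deterministic approaches we know of rely on decompositions. Li~\cite{Li21} and Henzinger, Li, Rao and Wang~\cite{HLRW24} derandomize Karger's algorithm and solve the global problem in almost-linear and near-linear time, respectively. The deterministic Gomory--Hu tree algorithms~\cite{AKL+25,PY25} solve the Steiner problem as a special case, using expander decomposition. The short algorithms of Saranurak~\cite{Sar21} and of El-Hayek, Henzinger and Zheng~\cite{EHZ26} also use expander decomposition, and apply only to simple graphs.

\subsection{Our Techniques}

As in~\cite{LP20}, we maintain a shrinking set $U\subseteq T$. In each round we compute the weight $\mu$ of the lightest cut that isolates one terminal of $U$. Having recorded that cut, we only need to preserve the cuts lighter than $\mu$. These have at least two terminals of $U$ on each side.

\paragraph{Discarding Terminals.}
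Choose $A\subseteq U$, offer each terminal of $A$ a supply of $\mu/2$, and route as much as possible to $U\sm A$. Discard the terminals on the sink side of the resulting min-cut that belong to $A$; all of their supply is routed. If every terminal on one side of some cut is discarded, and there are at least two of them, then at least $\mu$ units of flow cross that cut. So no cut lighter than $\mu$ is lost, whichever $A$ we choose.

\paragraph{Choosing the Sources.}
It remains to choose $A$ so that many terminals are discarded. By the Lov\'asz--Cherkassky theorem~\cite{Lov76,Che77}, there is a fractional packing of paths between distinct terminals in which each terminal is an endpoint of $\mu$ units. If $A$ is a random eighth of $U$, most of the paths that start in $A$ end outside it. This reasoning involves only \emph{pairs} of terminals, so the $O(\log n)$ sets defined by an error-correcting code should do as well as random ones. The multiflow serves only as motivation. Our proof works with the computed cuts: if they discarded few terminals, we could pack so many isolating cuts into them that one would be lighter than $\mu$. The packing is the standard growing of disjoint balls around terminals, familiar from the multiway cut linear program (see, e.g.,~\cite{Vaz01}).

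\section{Minimum Isolating Cuts}

We first fix notation. For $S\subseteq V$, let $\pt S$ be the set of edges with exactly one endpoint in $S$, and let $w(\pt S)$ be their total weight. We say that $S$ \emph{splits} $U$ if $S\cap U$ and $U\sm S$ are both nonempty. We assume that the weights are positive and that $G$ is connected. (If the terminals lie in different components, the answer is $0$; otherwise, keep only their component.) Contraction keeps parallel edges and deletes loops. We use a max-flow call only to obtain an $s$--$t$ min-cut, which takes $O(m)$ further time.

\begin{definition}[Isolating cuts]
Let $U\subseteq V$ with $|U|\ge2$. A set $S\subseteq V$ \emph{isolates} $u\in U$ if $S\cap U=\{u\}$. We write $\mu(U)>0$ for the minimum of $w(\pt S)$ over all sets $S$ that isolate some terminal of $U$.
\end{definition}

The next lemma and its proof are due to Li and Panigrahi~\cite{LP20}, and were found independently by Abboud, Krauthgamer and Trabelsi~\cite{AKT21}. We give the proof in full.

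\begin{lemma}[Isolating cut lemma]\label{lem:iso}
An isolating set of weight $\mu(U)$ can be found with $\lceil\lg|U|\rceil+1$ max-flow calls and $O(m\log|U|)$ additional time. The calls have at most $n+2$ vertices and $2m$ edges, and are unweighted if $G$ is.
\end{lemma}

\begin{proof}
Number the terminals $0,\dots,|U|-1$. For each of the $\lceil\lg|U|\rceil$ bit positions, compute a min-cut between the terminals with bit $0$ and those with bit $1$, by contracting these two classes to $s$ and $t$. For $u\in U$, let $C_u$ be the intersection of the sides containing $u$. Any two terminals differ in some bit, so the sets $C_u$ are disjoint and $C_u\cap U=\{u\}$.

Let $S$ isolate $u$, and let $Y$ be the side containing $u$ of one of these cuts. The set $S\cup Y$ contains the same terminals as $Y$, so $w(\pt(S\cup Y))\ge w(\pt Y)$. By submodularity,
\[
w(\pt(S\cap Y))\le w(\pt S)+w(\pt Y)-w(\pt(S\cup Y))\le w(\pt S),
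\]
and $S\cap Y$ still isolates $u$. Intersecting with each side in turn shows that some lightest set isolating $u$ is contained in $C_u$.

For each $u$, take a copy of $G$ with $V\sm C_u$ contracted to one vertex. Glue the copies by identifying all the terminals into a source $s$ and all the contracted vertices into a sink $t$. Each edge of $G$ appears at most twice, since the $C_u$ are disjoint. An $s$--$t$ cut of this graph is an independent choice, for each $u$, of a set $S_u$ with $u\in S_u\subseteq C_u$, and its weight is $\sum_u w(\pt S_u)$. One more call therefore minimizes every $w(\pt S_u)$. Return the lightest $S_u$.
\end{proof}

\section{Deterministic Algorithm for Minimum Steiner Cut}

Algorithm~\ref{alg:main} alternates Lemma~\ref{lem:iso} with the following step.

\begin{theorem}[Sparsification]\label{thm:sparse}
Given $U\subseteq V$ with $|U|\ge2$ and the value $\mu=\mu(U)$, we can deterministically compute $U'\subseteq U$ such that
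\begin{enumerate}
\item every set $S$ that splits $U$ and has $w(\pt S)<\mu$ also splits $U'$, and
\item $|U'|\le\frac{15}{16}|U|$.
\end{enumerate}
This takes $O(\log|U|)$ max-flow calls and $O(m\log|U|)$ additional time. The calls have at most $n+2$ vertices and $4m$ edges, and are unweighted if $G$ is.
\end{theorem}

\begin{algorithm}
\caption{SteinerMincut$(G,T)$}\label{alg:main}
\begin{algorithmic}[1]
\State $U\gets T$
\While{$|U|\ge2$}
  \State Find and record an isolating set of weight $\mu=\mu(U)$ \Comment{Lemma~\ref{lem:iso}}
  \State Compute $U'$ from $U$ and $\mu$, and set $U\gets U'$ \Comment{Theorem~\ref{thm:sparse}}
\EndWhile
\State \Return the lightest recorded set
\end{algorithmic}
\end{algorithm}

We first deduce the main theorem, and then prove Theorem~\ref{thm:sparse} in the remaining subsections.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every recorded set splits a subset of $T$, so it splits $T$. Let $S^*$ be a side of a Steiner min-cut, and suppose that every recorded set is heavier than $S^*$. Initially $S^*$ splits $U$, and by property~1 it still does after each round. This is impossible, because $|U|\le1$ at the end. So the output is optimal. By property~2 there are $O(\log|T|)$ rounds, each with $O(\log|T|)$ calls and $O(m\log|T|)$ additional time.
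\end{proof}

\subsection{Sparsification Algorithm}

The candidate source sets depend only on $U$, and not on the graph. They are constructed in Section~\ref{sec:code}.

\begin{lemma}[Source sets]\label{lem:code}
Let $q=16\lceil\lg|U|\rceil$ and $N=8q$. In deterministic $O(|U|\log|U|)$ time, we can construct $A_1,\dots,A_N\subseteq U$ such that each terminal lies in exactly $q$ of the sets, and any two distinct terminals lie together in at most $q/4$ of them.
\end{lemma}

For each $j\in[N]$, find a set $X_j\subseteq V$ that minimizes
\[
f(X):=w(\pt X)-\frac\mu2\,|X\cap U|\qquad\text{subject to}\qquad X\cap U\subseteq A_j,
\]
and let $D_j:=A_j\sm X_j$. Output $U':=U\sm D_j$ for the largest $D_j$.

Each $X_j$ costs one max-flow call. Add new vertices $s$ and $t$ to $G$, merge $U\sm A_j$ into $t$, and join $s$ to each terminal of $A_j$ by an edge of weight $\mu/2$. The source sides of $s$--$t$ cuts are the sets $\{s\}\cup X$ with $X\cap U\subseteq A_j$, and such a cut has weight
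\[
w(\pt X)+\frac\mu2|A_j\sm X|=f(X)+\frac\mu2|A_j|.
\]
If the weights of $G$ are integers, we double all weights of this instance to keep them integral. If $G$ is unweighted, this amounts to taking two copies of each edge of $G$, and $\mu$ parallel edges from $s$ to each $u\in A_j$. Since $\{u\}$ isolates $u$, we have $\mu\le\deg(u)$, so there are at most $2m+\sum_u\deg(u)\le4m$ edges. This gives the resource bounds of Theorem~\ref{thm:sparse}.

\subsection{Preserving the Light Cuts}

Property~1 follows by applying the next claim to both $S$ and $V\sm S$. It holds for every $j$, and uses nothing about the sets $A_j$.

\begin{claim}\label{clm:hit}
If $S\cap U\neq\emptyset$ and $w(\pt S)<\mu$, then $S$ contains a terminal of $U\sm D_j$.
\end{claim}

\begin{proof}
Since $w(\pt S)<\mu$, the set $S$ is not isolating, so $|S\cap U|\ge2$. Suppose that $S\cap U\subseteq D_j$. Then $X_j\cup S$ is feasible in the problem defining $X_j$, and it contains $|S\cap U|$ more terminals than $X_j$. As $w(\pt(X_j\cup S))\le w(\pt X_j)+w(\pt S)$, we get
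\[
f(X_j\cup S)-f(X_j)\le w(\pt S)-\frac\mu2|S\cap U|\le w(\pt S)-\mu<0,
\]
contradicting the choice of $X_j$.
\end{proof}

\subsection{Size Bound}

The following lemma says that sets which contain many terminals, but rarely the same pair, must have large total boundary.

\begin{lemma}[Packing]\label{lem:pack}
Let $X_1,\dots,X_N\subseteq V$, and let $b\ge0$ be an integer such that any two distinct terminals of $U$ lie together in at most $b$ of these sets. Then
\[
\sum_j w(\pt X_j)\ \ge\ \mu\cdot\Big(\sum_j|X_j\cap U|-b|U|\Big).
\]
\end{lemma}

\begin{proof}
For $x,y\in V$, let $d(x,y)$ be the number of indices $j$ such that $X_j$ contains exactly one of $x$ and $y$. This is a Hamming distance, so it obeys the triangle inequality. For $u\in U$, let
\[
r_u:=\max\big\{0,\ |\{j:u\in X_j\}|-b\big\}.
\]
If $u,v\in U$ are distinct, then at least $r_u$ of the sets contain $u$ but not $v$, and at least $r_v$ contain $v$ but not $u$. Hence
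\begin{equation}\label{eq:far}
d(u,v)\ge r_u+r_v .
\end{equation}
Consider the balls $B(u,r):=\{x\in V:d(u,x)<r\}$ for $u\in U$ and $r=1,\dots,r_u$, counted with multiplicity. By~\eqref{eq:far}, each ball isolates its center, and balls with different centers are disjoint.

We claim that an edge $xy$ is in the boundary of at most $d(x,y)$ balls. Suppose first that all balls containing $x$ or $y$ have the same center $u$. Then at most $|d(u,x)-d(u,y)|\le d(x,y)$ of them contain exactly one endpoint. Otherwise, $x$ is in a ball centered at some $u$, and $y$ is in a ball centered at some $v\ne u$. The number of balls containing $x$ or $y$ is then
\[
\big(r_u-d(u,x)\big)+\big(r_v-d(v,y)\big)\le d(u,v)-d(u,x)-d(v,y)\le d(x,y).
\]
This proves the claim. Every ball has boundary weight at least $\mu$, so
\[
\sum_j w(\pt X_j)=\sum_{xy\in E}w(xy)\,d(x,y)\ \ge\ \sum_{u\in U}\sum_{r=1}^{r_u}w(\pt B(u,r))\ \ge\ \mu\sum_{u\in U}r_u .
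\]
Finally, $\sum_u r_u\ge\sum_j|X_j\cap U|-b|U|$ by the definition of $r_u$.
\end{proof}

\begin{corollary}\label{cor:size}
Some $D_j$ has at least $|U|/16$ terminals.
\end{corollary}

\begin{proof}
Let $M:=\sum_j|X_j\cap U|$. Since $X_j\cap U\subseteq A_j$, Lemma~\ref{lem:pack} applies with $b=q/4$. On the other hand, $f(X_j)\le f(\emptyset)=0$ for every $j$. Therefore
\[
\mu\Big(M-\frac{q|U|}4\Big)\ \le\ \sum_j w(\pt X_j)\ \le\ \frac\mu2\,M,
\]
which gives $M\le q|U|/2$. It follows that $\sum_j|D_j|=\sum_j|A_j|-M=q|U|-M\ge q|U|/2$. So the largest $D_j$ has size at least $q|U|/(2N)=|U|/16$.
\end{proof}

This is property~2. To finish the proof of Theorem~\ref{thm:sparse}, it only remains to construct the source sets.

\subsection{Constructing the Source Sets}\label{sec:code}

We use the standard passage from codes to set systems~\cite{KS64}. The code is the greedy one of Gilbert and Varshamov, built by the method of conditional expectations (compare~\cite{PR11}).

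\begin{proof}[Proof of Lemma~\ref{lem:code}]
Let $L=\lceil\lg|U|\rceil$, so that $q=16L$. Let $\Sigma=\{0,1\}^3$, viewed as a group of eight symbols under XOR. It suffices to find $2^L$ words in $\Sigma^q$, any two of which agree in at most $4L$ positions. We then give the terminals distinct words and, for each position $i$ and symbol $\sigma$, form the set of terminals whose word has $\sigma$ in position $i$.

Start from the subgroup $C=\{0\}$ of $\Sigma^q$, and double it $L$ times as follows. Find a word $g$ that agrees with every word of $C$ in at most $4L$ positions, and replace $C$ by the subgroup $C\cup(C+g)$. This preserves the bound on agreements: for $c,c'\in C$, the words $c+g$ and $c'+g$ agree where $c$ and $c'$ do, and the words $c$ and $c'+g$ agree where $c+c'\in C$ and $g$ do.

To find $g$, fix its symbols from left to right. Let $a(c)$ be the number of agreements so far between $g$ and $c$, and let $\Phi=\sum_{c\in C}2^{a(c)}$. Initially $\Phi=|C|\le2^L$. The increases in $\Phi$ caused by the eight choices of the next symbol sum to $\Phi$, so the best choice multiplies $\Phi$ by at most $9/8$. Since $(9/8)^{16}<8$, at the end every $c\in C$ satisfies
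\[
2^{a(c)}\le\Phi\le2^L(9/8)^{16L}<2^{4L},
\]
as required. A doubling takes $O(q|C|)$ operations on $O(L)$-bit integers, for a total of $O(q2^L)=O(|U|\log|U|)$.
\end{proof}

\begin{remark}
If any poly-logarithmic bound will do, a Reed--Solomon code can replace this subsection. Take a prime $p\in[4L,8L]$, and read the $L$-bit number of each terminal $u$ as the coefficients of a polynomial $P_u$ over $\mathbb F_p$. Use the $N=p^2$ sets $\{u:P_u(x)=y\}$ for $x,y\in\mathbb F_p$. Each terminal lies in $q=p$ of them, and each pair in fewer than $L\le q/4$. The proof of Corollary~\ref{cor:size}, with $b=L$, discards a $1/(2p)$ fraction of $U$ per round, for $O(\log^4|T|)$ calls in all.
\end{remark}

\section{Conclusion}

We have reduced the minimum Steiner cut problem deterministically to $O(\log^2 n)$ maximum flows, using only isolating cuts, a code, and a packing of balls. Two questions are left open here. The first is whether $O(\log n)$ calls suffice. The second is whether the same way of discarding terminals can remove expander decomposition from the deterministic construction of Gomory--Hu trees. There one must also preserve cuts that are much heavier than the lightest isolating cut, which our argument does not do.

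\end{document}
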